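# The asymptotic number of polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n,d)$ be the number of Boolean polynomial threshold functions of degree at most $d$ in $n$ variables, and let $m=\binom n{\le d}$. We prove that
$$T(n,d)=\bigl(1+O(m^{-c})\bigr)\,\frac{2^{\,n(m-1)+1}}{(m-1)!}\qquad(2\le d\le cn)$$
for an absolute constant $c>0$. For $d\ge2$ in this range, only the logarithm of $T(n,d)$ was known asymptotically. We also show that the associated random $m\times m$ matrix is singular with exponentially small probability, and we improve the known logarithmic estimates for larger degrees.

## 1. Introduction

Put $X=\{0,1\}^n$, $N=2^n$ and $m=\binom n{\le d}$. Let $T(n,d)$ count the functions $\operatorname{sgn}P$ on $X$, where $P$ is a real polynomial of degree at most $d$ with no zero on $X$. The cube $\{-1,1\}^n$ gives the same count. Write
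$$v(x)=\Bigl(\prod_{i\in I}x_i\Bigr)_{|I|\le d}\in\mathbb Z^m .$$
Then $T(n,d)$ is the number of regions of the hyperplane arrangement $\{v(x)^\perp:x\in X\}$, so Schläfli's bound gives
$$T(n,d)\le Q(n,d):=2\binom{N-1}{\le m-1}.$$
Baldi and Vershynin [BV, Conjecture 8.2], following Anthony [A1], state the conjecture that $T(n,d)\sim Q(n,d)$. They remark that it may hold only after taking logarithms.

### Previous results

Baldi and Vershynin [BV] proved that $(1-C/\log n)^d\,nm\le\log_2T(n,d)\le nm$ for $d\le n^{0.9}$.

For $d=1$, Xie [X] proved the conjecture with relative error $O(n^{-99})$. The asymptotic formula had been claimed earlier by Irmatov; see the discussion in [X]. For $d\ge\lceil n/2\rceil$, Anthony [A3] proved $T\sim Q\sim2^N$.

For $2\le d<n/2$, the best known bounds are those of Anthony [A2]. For large $n$ he proved:

* $\log_2(Q/T)\le(n+1)\log_2(N/m)+C$ for $2\le d\le10^{-4}n$;
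* $\log_2(Q/T)\le Cm\ln(e/\varepsilon)$ for $2\le d\le(\frac12-\varepsilon)n$ and $\varepsilon\ge n^{-1/3}$;
* $\log T=(1-O((\log n)^2/n))\log Q$, uniformly in $d$.

Even for $d=2$, these leave a factor $2^{\Theta(n^2)}$ between the upper and lower bounds on $T$.

### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that, for $2\le d\le cn$,
$$(1-Cm^{-c})\,Q(n,d)\le T(n,d)\le Q(n,d).$$

Together with [X], this proves the conjecture for every fixed degree and throughout the range $d\le n^{0.9}$ of [BV].

We apply linear-algebra terms to points of $X$ through the map $v$, working over $\mathbb Q$ unless stated otherwise. For a set or tuple $S$ of points, let $\operatorname{ex}(S)$ be the number of points of $X\setminus S$ in the span of $S$.

**Theorem 2.** There are absolute constants $c,C>0$ with the following property. Let $2\le d\le cn$, let $x_1,\dots,x_m$ be independent uniform points of $X$, and let $S=(x_1,\dots,x_{m-1})$.

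(a) For all $t\ge1$, $\ \Pr(S\text{ is linearly independent and }\operatorname{ex}(S)\ge t)\le Ct^{-c}$.

(b) The matrix with rows $v(x_1),\dots,v(x_m)$ is singular with probability at most $C2^{-cn}$.

The best previous bound in (b) was $O_d((\log n)^{C_d}/\sqrt n)$ for fixed $d$. It is due to Luh [L], who also asked whether $d$ can be allowed to grow.

A separate short argument treats larger degrees.

**Theorem 3.** There are absolute constants $c,C>0$ such that, if $1\le d=(\frac12-\varepsilon)n$ with $\varepsilon>0$, then
$$\log_2(Q/T)\le Cn^2e^{-c\varepsilon^2d}\,m .$$
Moreover, $\log T=(1-O((\log n)/n))\log Q$ uniformly in $1\le d\le n$.

When $d/n$ is fixed in $(0,\frac12)$, this improves the error $O(m)$ of [A2] by a factor exponential in $n$.

Our constant $c$ in Theorem 1 is much smaller than $10^{-4}$. Thus the first bound of [A2] remains the best one for $cn<d\le10^{-4}n$, and the conjecture remains open for $cn<d<n/2$.

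### Method

By the broken circuit theorem, it suffices to show that $m-1$ random points typically span a hyperplane containing only $o(m)$ further points. Reduction modulo a fixed prime $p$ cannot show this directly, since the reduced hyperplane contains about $N/p$ points.

We therefore use two primes in different roles. A large prime $q$ shows that the further points do not concentrate on smaller subspaces. Powers of $2$ give neighbourhoods of the hyperplane, which act as the cells in an incidence bound of Szemerédi–Trotter type (Lemma 8). That bound shows that there are too few such hyperplanes for a random sample to be likely to span one.

## 2. Preliminaries

Polynomials are multilinear and of degree at most $d$. The *weight* $\operatorname{wt}(P)$ is the fraction of $X$ on which $P\ne0$. The next lemma collects standard facts; see [KS] for sharp rank bounds.

**Lemma 4.** Over any field, the following hold for $Y\subseteq X$.

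(a) If $|Y|<2^{d+1}$, then $Y$ is linearly independent.

(b) If $|Y|\ge2^j$ for an integer $j\ge 0$, then $Y$ has rank at least $\binom j{\le d}$.

(c) Every nonzero polynomial has weight at least $2^{-d}$. If $d\le n/4$, the polynomials supported in a given set of size $uN$ form a space of dimension at most $2u^2m$.

*Proof.* Order the monomials by degree and then lexicographically. Let $\mathcal D$ consist of the sets $I\subseteq[n]$ whose monomial, restricted to $Y$, is not a combination of earlier monomials. Then $|\mathcal D|=|Y|$, and the rank of $Y$ is the number of members of $\mathcal D$ of size at most $d$. Multiplying a relation by a variable shows that $\mathcal D$ is closed under taking subsets. This gives (a), and hence (b) for $j\le d$.

Let $j>d$. If $\mathcal D$ has at least $\binom ji$ members of size $i$ for some $d\le i\le j$, then (b) follows from the Kruskal–Katona theorem. Otherwise $\mathcal D$ has no member of size $j$ or more, and has at most $\sum_{i>d}\binom ji$ members of size greater than $d$. Again (b) follows.

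For (c), let $Y$ be the complement of the given set. The complement $\mathcal U$ of $\mathcal D$ is closed upwards and has $uN$ members. The dimension in question, say $\alpha m$, is the number of members of $\mathcal U$ of size at most $d$. If $\alpha>0$, then $u\ge2^{-d}$. Also, $\mathcal U$ has density at least $\alpha$ in every level $i\ge d$. For independent uniform $I,J\subseteq[n]$ and $d\le n/4$ we have $\Pr(|I\cap J|\ge d)\ge\frac12$. Hence $\alpha/2\le\Pr(I\cap J\in\mathcal U)\le u^2$. ∎

We use two further elementary facts, valid over any field $F$.

**(O)** An affine subspace of $F^k$ of dimension $r$ contains at most $2^r$ points of $\{0,1\}^k$ [O].

**(R)** Suppose a random vector lies in each fixed subspace of dimension at most $r$ with probability at most $\theta\le1$. Then $k$ independent copies have rank at most $r$ with probability at most $2^k\theta^{k-r}$. Indeed, at least $k-r$ of them must lie in the span of their predecessors.

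In Sections 3, 5 and 6 we assume that $d\ge2$ and that $\gamma=d/n$ is sufficiently small. This forces $n$ to be large. The bounds $(n/d)^d\le m\le(en/d)^d$ show that $(\log m)/n\to0$ as $\gamma\to0$, and we have
$$\max(n^2/2,\,4^d)\le m\le N^{1/20},\qquad 2^{-d}m\ge n^2/16 .$$
Comparing consecutive binomial coefficients gives, for $h\le n/2$ and $d'\le d$,
$$\frac{\gamma m}2\le\binom n{\le d-1}\le2\gamma m,\qquad\binom{n-h}{\le d'}\ge e^{-4\gamma h}\binom n{\le d'}.\tag{1}$$

## 3. Estimates modulo a fixed prime

Fix a prime $p$. Throughout this section we work over $\mathbb F_p$, and $\gamma$ is small in terms of $p$ and any named parameter. Let $\pi_k$ be the maximum of
$$\Pr\Bigl(\sum_{i=1}^ka_iv(x_i)=z\Bigr)$$
over $a_i\in\mathbb F_p^*$ and $z\in\mathbb F_p^m$, where the $x_i$ are independent and uniform in $X$. By conditioning, $\pi_k$ is nonincreasing in $k$.

The next proof combines rank exposure, as in [ASW], with a Hölder argument in the style of Halász [H].

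**Lemma 5.** Fix $\varepsilon>0$.

(a) $\pi_k\le(k/m)^{10k}$ for $1\le k\le\gamma m/8$.

(b) $\pi_k\le2^{-m/200}$ for $k\ge\gamma m/8$.

(c) $\pi_k\le p^{-m}e^{\varepsilon m}$ for $k\ge\varepsilon m$.

*Proof.* Let $w_j(x)$ be the vector of monomials of degree at most $d-1$ in the first $j$ coordinates of $x$. We first show that
$$k\le\binom{n-2\ell}{\le d-1}\quad\Longrightarrow\quad\pi_k\le2^{k+1-\ell k/2}.\tag{2}$$
By Lemma 4(b) and (R), the vectors $w_{n-\ell}(x_i)$ have rank at most $k/2$ with probability at most $2^{k-\ell k/2}$. Condition on the first $n-\ell$ coordinates of all the points, and suppose that the rank is larger. For each $j>n-\ell$, the equation prescribes $\sum_ia_ix_{ij}w_{n-\ell}(x_i)$. These $\ell$ events are independent, and by (O) each has probability at most $2^{-k/2}$. This proves (2).

For (a), put $y=m/k\ge8/\gamma$ and $\ell=\lceil24\log_2y\rceil\le n/4$. By (1),
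$$\binom{n-2\ell}{\le d-1}\ge\frac\gamma2\,y^{1-300\gamma}\,k\ge k .$$
So (2) gives $\pi_k\le2^{k+1}y^{-12k}\le y^{-10k}$.

For (b), apply (2) with $k=\lfloor\gamma m/8\rfloor$ and $\ell=\lfloor1/(8\gamma)\rfloor$, as (1) permits. Here $(\ell k/2-k-1)/m\to1/128$ as $\gamma\to0$.

For (c), choose an integer $L$ with $\sum_{a=0}^{p-1}|\cos(\pi a/p)|^L\le e^{\varepsilon/2}$. By monotonicity we may assume that the points form $L$ groups of size $g=\lfloor\varepsilon m/L\rfloor$. Choose an integer $u=u(p,\varepsilon)$ with $2^{g-ug/2}\le p^{-2m}$.

For $u\le j<n$ put $r_j=\binom{j-u}{\le d-1}$, so that $r_j\le g/2$ by (1). Let $\mathcal A_j$ be the event that, in every group, the vectors $w_j(x_i)$ have rank at least $r_j$. By Lemma 4(b) and (R), $\mathcal A_j$ fails with probability at most $Lp^{-2m}$.

Condition on the first $j$ coordinates, and suppose that $\mathcal A_j$ holds. By Fourier inversion, $\sum_ia_ix_{i,j+1}w_j(x_i)$ takes its prescribed value with probability at most
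$$\mathbb E_\xi\prod_i\bigl|\cos(\pi a_i\,\xi\cdot w_j(x_i)/p)\bigr|\le(e^{\varepsilon/2}/p)^{r_j},$$
where $\xi$ is a uniform vector over $\mathbb F_p$. For the inequality, apply Hölder's inequality to the $L$ groups and keep $r_j$ linearly independent vectors in each.

Finally, $m\ge\sum_jr_j=\binom{n-u}{\le d}-1\ge(1-4\gamma u)m-1$. Exposing the coordinates in order gives
$$\pi_k\le e^{\varepsilon m/2}p^{-(1-4\gamma u)m+1}+nLp^{-2m}\le p^{-m}e^{\varepsilon m}.\qquad∎$$

Define the *bias* of a polynomial by $b(P)=\mathbb E_x\exp(2\pi iP(x)/p)$.

**Lemma 6.** Fix $\varepsilon>0$.

(a) $\sum_P|b(P)|^{\varepsilon m}\le e^{\varepsilon m}$.

(b) $\sum_{0<\operatorname{wt}(P)\le1/4}e^{-\varepsilon m\operatorname{wt}(P)}\le1/N$.

(c) $\pi_k\le(p+1)p^{-m}$ for $k\ge m/4$.

*Proof.* (a) Take an even $k\in[\varepsilon m/2,\varepsilon m]$. By orthogonality,
$$\sum_P|b(P)|^k=p^m\Pr\Bigl(\sum_{i\le k}(-1)^iv(x_i)=0\Bigr).$$
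Now apply Lemma 5(c).

(b) Let $F(w)$ count the polynomials of weight at most $w$. We claim that, for $2^{-d}\le w\le1/16$,
$$F(w)^2\le F(2w)\exp\bigl(C_pw^2\ln(1/w)\,m\bigr).\tag{3}$$

First fix $U\subseteq X$ with $|U|\le2wN$. Let $\mathcal F_U$ be the set of polynomials with at most $2w^2N$ nonzero values outside $U$. To bound its size, choose points successively as follows.

Suppose the polynomials vanishing at the points chosen so far form a space of dimension $a>32w^2m$. By Lemma 4(c), the union of their supports has density at least $\sqrt{a/(2m)}>4w$. Choose the next point uniformly from this union with $U$ removed. This lowers $a$ by one. Stop when $a\le32w^2m$.

For a fixed $P\in\mathcal F_U$, the expected number of chosen points at which $P\ne0$ is at most
$$\sum_{a=1}^m4w^2\sqrt{2m/a}\le12w^2m .$$
So, for some choice of the points, at least half of the members of $\mathcal F_U$ have at most $24w^2m$ nonzero values there. These values determine $P$ up to $p^{32w^2m}$ possibilities. Hence
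$$|\mathcal F_U|\le2\binom m{\le24w^2m}p^{56w^2m}.$$

Now choose $P_1,P_2$ independently and uniformly among the polynomials of weight at most $w$. This family is invariant under the substitutions $x_i\mapsto1-x_i$, so $\Pr(P_1(x)\ne0)\le w$ for every $x$. Therefore, for at least half of the pairs, the two supports share at most $2w^2N$ points. For such a pair, $P_1\in\mathcal F_U$, where $U$ is the support of $P_1+P_2$. Thus $F(w)^2\le2F(2w)\max_U|\mathcal F_U|$. Since $w^2m\ge1$, this proves (3).

Writing $f(w)=\ln F(w)/(wm)$, inequality (3) gives
$$f(w)\le f(2w)+C_pw\ln(1/w).$$
Choose a dyadic $w_0\le1/16$ such that these increments, summed over dyadic $w\le w_0$, total at most $\varepsilon/8$. Weight at most $1/4$ implies $|b(P)|\ge1/2$. So (a), with a small enough parameter, gives $\ln F(1/4)\le\varepsilon w_0m/8$.

It follows that $F(w)\le e^{\varepsilon wm/4}$ for every dyadic $w\in[2^{-d},1/4]$. Grouping the weights into intervals $(w/2,w]$ bounds the sum in (b) by $d\exp(-\varepsilon2^{-d}m/4)\le1/N$.

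(c) Fourier inversion and Hölder's inequality give $p^m\pi_k\le\sum_P|b(P)|^{m/4}$. Let $\Delta(P)=\min_{a\in\mathbb F_p}\operatorname{wt}(P-a)$. For independent uniform $x,y$ we have $\Pr(P(x)\ne P(y))\ge\Delta(P)$. Expanding $|b(P)|^2$ therefore gives $|b(P)|\le e^{-\theta\Delta(P)}$ for some $\theta=\theta(p)>0$.

The constant polynomials contribute $p$ to the sum. Those with $0<\Delta\le1/4$ contribute at most $p/N$, by (b). By (a) with a small parameter $\varepsilon'$, the rest contribute at most $e^{\varepsilon'm-\theta m/32}\le1/2$. ∎

Put $\zeta_p=3/(2p)$. Call a tuple $S$ of points *$p$-good* if it has the following two properties.

* **(G1)** Its points are distinct. For every $B\subseteq X\setminus S$ with $|B|\le2$, every nonzero linear relation modulo $p$ on $S\cup B$ has at least $(1-\zeta_p)m$ nonzero coefficients on $S$.
* **(G2)** Every nonzero polynomial over $\mathbb F_p$ that vanishes on $S$ has between $N/(2p)$ and $3N/(2p)$ zeros in $X$.

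Let $\kappa_p(S)$ be the number of nonzero linear relations on $S$ modulo $p$. For $p=2$, first-moment estimates of this quantity appear in [BHSS], [A2] and [L].

**Proposition 7.** Let $S$ consist of $s$ independent uniform points, where $m-n\le s<m$. Then
$$\Pr(S\text{ is not }p\text{-good})\le N^{-1/2},\qquad\mathbb E\bigl[\kappa_p(S)\,\mathbf 1_{S\text{ is }p\text{-good}}\bigr]\le(p+1)p^{s-m}.$$

*Proof.* Since $1-\zeta_p\ge1/4$, the second bound follows by summing Lemma 6(c) over coefficient vectors.

A repeated point has probability at most $m^2/N\le N^{-0.9}$. Next consider a relation violating (G1), with $k$ nonzero coefficients on $S$.

*Case $k\le n/4$.* The relation has support of size $h\le k+2$. Lemma 4(a) gives $h\ge8$, so $k\ge6$. Let $a_x$ be its coefficients. Since $d\ge2$, the affine functions on the support form a totally isotropic subspace for the nondegenerate form $\sum_xa_xf(x)g(x)$. This subspace has dimension at most $h/2\le2k/3$.

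So the $k$ sample points, viewed as vectors in $\mathbb F_p^n$, have rank at most $2k/3$. By (O) and (R), this case has probability at most
$$\sum_{k\ge6}(2mN^{-1/4})^k=O(N^{-6/5}).$$

In the remaining cases we take a union bound over the at most $(pN)^2$ vectors that $B$ can contribute. Fix a small $\delta>0$ with $(ep/\delta)^\delta\le2^{1/400}$.

*Case $n/4<k\le\delta m$.* There are at most $(epm/k)^k$ coefficient vectors on $S$ with $k$ nonzero entries. Lemma 5(a) and (b) give $(epm/k)^k\pi_k\le N^{-5}$. The total probability is at most $mp^2N^{-3}$.

*Case $\delta m<k<(1-\zeta_p)m$.* By Hoeffding's inequality, there are at most $p^me^{-m/(2p^2)}$ coefficient vectors in all. By Lemma 5(c), the total probability is at most $(pN)^2e^{-m/(4p^2)}\le1/N$.

It remains to treat (G2). Polynomials with fewer than $N/(2p)$ zeros contribute probability at most $p^m(2p)^{-s}\le1/N$. Nonzero polynomials of weight at most $1/4$ contribute at most $1/N$, by Lemma 6(b).

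The fraction of zeros of $P$ equals $p^{-1}\sum_{a\in\mathbb F_p}b(aP)$. If it exceeds $3/(2p)$, then $|b(aP)|\ge1/(2p)$ for some $a\ne0$. By Lemma 6(a) there are at most $p(2pe)^{\varepsilon m}$ such $P$. Each one of weight greater than $1/4$ vanishes on $S$ with probability at most $(3/4)^s$. For small $\varepsilon$, these contribute at most $1/N$ in total. ∎

## 4. A 2-adic incidence bound

The following lemma is an arithmetic analogue of the Elekes–Tóth bound for rich nondegenerate hyperplanes [ET]. For our application it is essential that its constant grows only exponentially with the dimension.

**Lemma 8.** Let $2\le k\le R$ and $K\ge1$ be integers, and let $\rho>0$. Let $\mu$ be a finitely supported measure of total mass at most $1$ on a lattice $A\cong\mathbb Z^{R+1}$. Let $\mathcal H$ be a family of subgroups $H=\ker P$, where $P:A\to\mathbb Z$ is a surjective homomorphism. Assume the following.

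1. $\mu(H)\ge\rho$ for all $H\in\mathcal H$, and $\mu(H\cap H')\le\rho/(64K)$ for distinct $H,H'\in\mathcal H$.
2. For each $H$ there is $j=j(H)\ge1$ such that the subgroups $Z_i=P^{-1}(2^i\mathbb Z)$ satisfy $\mu(Z_{j+1})\le K\rho<\mu(Z_j)$.
3. For this $j$, with probability at least $1/2$, $k$ independent samples from $\mu$ conditioned on $Z_j$ are linearly independent in $A/2A$.

Then $|\mathcal H|\,\rho^R\le2^{9R+11}K^{2-k}$.

*Proof.* The family is finite by assumption 1. For $w=2^iK\rho$ with $i\ge0$, let $\mathcal H_w$ consist of those $H$ with $w<\mu(Z_j)\le2w$.

For a tuple $\tau\in A^R$, put $\Lambda_i(\tau)=\langle\tau\rangle+2^iA$, where $\langle\tau\rangle$ is the subgroup generated by $\tau$. Say that $\tau$ *captures* $H$ if, with $j=j(H)$,
$$\tau\in Z_j^R\qquad\text{and}\qquad\mu(H\cap\Lambda_j(\tau))\ge\rho/2 .$$
We count capturing pairs in two ways.

*Each $H\in\mathcal H_w$ is captured by many tuples.* We have $Z_j/2^jA\cong(\mathbb Z/2^j\mathbb Z)^R$. Every subgroup $M$ of this group has $\dim_{\mathbb F_2}M/2M\le R$. Moreover, a subset generates $M$ exactly when it spans $M/2M$. So every generating set of $M$ contains a generating set of size at most $R$.

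Sample $y_1,\dots,y_k$ from $\mu$ conditioned on $Z_j$, and $z_1,\dots,z_{8R+1}$ from $\mu$ conditioned on $H$, all independently. Modulo $2^jA$, at most $R$ of the $z_i$ lie outside the subgroup generated by the other $z$'s. By symmetry,
$$\Pr\bigl(z_{8R+1}\notin\langle z_1,\dots,z_{8R}\rangle+2^jA\bigr)<1/8 .$$
By Markov's inequality, with probability at least $3/4$ the subgroup $\langle z_1,\dots,z_{8R}\rangle+2^jA$ contains at least half of the mass of $H$. With probability at least $1/4$, this holds and the $y_i$ are also linearly independent in $A/2A$.

On that event, let $M$ be the group generated modulo $2^jA$ by the $y_i$ and $z_1,\dots,z_{8R}$. Since $j\ge1$, the space $M/2M$ maps to $A/2A$, so the $y_i$ are independent in $M/2M$. Hence the $y_i$, together with some $R-k$ of the $z_i$, generate $M$. The resulting tuple captures $H$.

There are at most $2^{8R}$ choices for the indices of these $z_i$. By symmetry, the tuples capturing $H$ have $\mu^{\otimes R}$-measure at least
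$$2^{-8R-2}\,w^k\rho^{R-k}.\tag{4}$$

*Each tuple captures few $H\in\mathcal H_w$.* Fix $\tau$. If it captures $H\in\mathcal H_w$, then $\Lambda_j\subseteq Z_j$, so $\mu(\Lambda_j)\le2w$. Sort the captured $H$ by the integer $\lfloor4\mu(\Lambda_{j(H)})/\rho\rfloor$. This gives at most $9w/\rho$ classes.

Fix a class, and let $j'$ be the largest value of $j(H)$ in it. For each $H$ in the class we have $\Lambda_{j'}\subseteq\Lambda_j$ and $\mu(\Lambda_j\setminus\Lambda_{j'})\le\rho/4$. The subgroup $\Gamma=\Lambda_{j'}\cap Z_{j+1}$ therefore has index at most $2$ in $\Lambda_{j'}$ and satisfies
$$\mu(\Gamma)\le K\rho,\qquad\mu(\Gamma\cap H)\ge\rho/4 .$$

The lattice $\Lambda_{j'}$ has $2^{R+1}$ subgroups of index at most $2$. No such subgroup $\Gamma$ can arise from $8K$ different $H$, since inclusion–exclusion would then give
$$\mu(\Gamma)\ge8K\cdot\frac\rho4-32K^2\cdot\frac\rho{64K}>K\rho .$$
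So $\tau$ captures at most $144K\,2^Rw/\rho$ members of $\mathcal H_w$.

Comparing this with (4) gives $|\mathcal H_w|\rho^R\le576K\,2^{9R}(w/\rho)^{1-k}$. Summing over $w$ proves the lemma. ∎

## 5. Proof of Theorem 2

Fix $K=2^{120}$, $\beta=1/(192K)$, and a prime $q$ with $q^{\beta/2}\ge2^{11}$. Take $\gamma$ small enough that Proposition 7 holds for both $p=2$ and $p=q$.

### Part (a)

We may assume that $t\le N$ and that $t$ exceeds a large absolute constant. Put
$$s=m-1,\qquad k=\Bigl\lfloor\tfrac1{11}\log_qt\Bigr\rfloor,\qquad R=10k,\qquad D=11k,\qquad\rho=t/N .$$
Let $\mathcal E$ be the set of $s$-tuples $S$ that are linearly independent, $2$-good and $q$-good, and satisfy
$$\kappa_2(S)<2^k,\qquad\kappa_q(S)<2^k,\qquad t\le\operatorname{ex}(S)<2t .$$
We shall prove that
$$\Pr(S\in\mathcal E)\le C2^{-3k}.\tag{5}$$

This suffices. By Proposition 7, the probability that $S$ is $p$-good with $\kappa_p(S)\ge2^k$ is at most $2^{1-k}$. Sum these bounds and (5) over the scales $t,2t,4t,\dots$. Then add the probability, at most $2N^{-1/2}\le2t^{-1/2}$, that $S$ fails to be good for one of the two primes.

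**Step 1: a 2-adic neighbourhood.** Fix $S\in\mathcal E$. Let $P$ be the polynomial with coprime integer coefficients that vanishes on $S$; it is unique up to sign. Put
$$E=\{x\in X\setminus S:P(x)=0\},\qquad Y_i=\{x\in X\setminus S:2^i\mid P(x)\}.$$
Then $|E|=\operatorname{ex}(S)$. Property (G2) for $q$ gives $t\le3N/(2q)\le N/(8K)$. Property (G2) for $2$ then gives $|Y_1|\ge N/4-m>Kt$. For large $i$ we have $Y_i=E$, and $|E|+R\le3t$. So there is a unique $j\ge1$ with
$$|Y_{j+1}|+R\le Kt<|Y_j|+R .\tag{6}$$

For an $R$-element subset $J_1\subseteq S$, put
$$S_0=S\setminus J_1,\qquad L=\mathbb Z^m\cap\operatorname{span}_{\mathbb Q}S_0,\qquad A=\mathbb Z^m/L\cong\mathbb Z^{R+1}.$$
Call $J_1$ *suitable* if the following hold.

* **(S1)** Every proper subspace of $\operatorname{span}_{\mathbb Q}S$ that contains $S_0$ contains fewer than $\beta|E|$ points of $E$.
* **(S2)** With probability at least $1/2$, $k$ independent uniform points of $Y_j\cup J_1$ are linearly independent in $A/2A$.

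Steps 2–4 show that at least half of the $D$-element subsets of $S$ contain a suitable set.

**Step 2: few collisions modulo each prime.** Let $J$ be a uniform $D$-element subset of $S$. For $p\in\{2,q\}$, let $V_p$ be the span of $S\setminus J$ modulo $p$. Let $\chi_p$ be the fraction of ordered pairs $(x,y)$ with $v(x)-v(y)\in V_p$. Here $x,y$ range over $Y_j$ when $p=2$, and over $E$ when $p=q$. Both sets have at least $t$ elements.

For $x\ne y$, the vector $v(x)-v(y)$ has at most $\kappa_p(S)+1\le2^k$ representations in terms of $S$ modulo $p$. By (G1), each representation has all its coefficients on $J$ equal to zero with probability at most $\zeta_p^D$. Since $t\ge q^D$,
$$\mathbb E_J\chi_p\le1/t+2^k\zeta_p^D\le2^{k+1}\zeta_p^D .$$
Similarly, $S\setminus J$ is dependent modulo $p$ with probability at most $2^k\zeta_p^D\le2^{-3k}$. By Markov's inequality, at least half of all $J$ satisfy
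$$\dim V_p=s-D,\qquad\chi_p\le2^{k+4}\zeta_p^D\qquad(p=2,q).\tag{7}$$

Fix such a $J$. By Cauchy–Schwarz, if a fraction $\alpha$ of the relevant set lies in at most $h$ cosets of $V_p$, then
$$\chi_p\ge\alpha^2/h.\tag{8}$$

**Step 3: obtaining (S1).** Consider the linear functionals on $\operatorname{span}_{\mathbb Q}S$ that vanish on $S\setminus J$. They are determined by their values on $J$. Call such a functional *rich* if it vanishes on at least $\beta|E|$ points of $E$.

Suppose there are $k$ linearly independent rich functionals. Then at least a $\beta/2$ fraction of the points of $E$ are zeros of at least $\beta k/2$ of them. So some subfamily, of size $i\ge\beta k/2$, has a common kernel $G$ containing at least a $\beta2^{-k-1}$ fraction of $E$.

The reduction of $G\cap\mathbb Z^m$ modulo $q$ has dimension $s-i$ and contains $V_q$. It is therefore a union of $q^{D-i}$ cosets of $V_q$. By (8),
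$$\chi_q\ge\beta^24^{-k-1}q^{\beta k/2-D}\ge\beta^22^{9k-2}q^{-D}.$$
But (7) gives $\chi_q\le2^{8k+4}q^{-D}$, because $(3/2)^{11}<2^7$. This is a contradiction for large $k$.

Hence the rich functionals span a space $\Phi$ of dimension less than $k$. Choose $J_0\subseteq J$ with $|J_0|=k$ such that restriction to $J_0$ is injective on $\Phi$, and put $J_1=J\setminus J_0$. No nonzero functional vanishing on $S_0=(S\setminus J)\cup J_0$ is rich. This proves (S1).

**Step 4: obtaining (S2).** The reduction $\bar L$ of $L$ modulo $2$ has dimension $s-R$ and contains $V_2$. Also $A/2A=\mathbb F_2^m/\bar L$. The span of $\bar L$ and at most $k$ further vectors is thus a union of at most $4^k$ cosets of $V_2$. By (7) and (8), the fraction of $Y_j$ in this span is at most
$$\bigl(2^{3k+4}(3/4)^{11k}\bigr)^{1/2}\le4\cdot2^{-3k/4}.$$
So the probability of dependence in (S2) is at most $k(4\cdot2^{-3k/4}+R/t)\le1/2$. Hence $J_1$ is suitable.

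**Step 5: counting.** By Steps 2–4, for every $S\in\mathcal E$ a uniform $R$-element subset is suitable with probability at least $2^{-D-1}$. The set $\mathcal E$ is invariant under permuting the tuple. Therefore
$$\Pr(S\in\mathcal E)\le2^{D+1}\Pr(S\in\mathcal E\text{ and its last }R\text{ points form a suitable set}).\tag{9}$$

Condition on the tuple $S_0$ of the first $s-R$ points, which we may assume is linearly independent. This fixes $A$. Give each point of $X\setminus S_0$ mass $1/N$, and let $\mu$ be the image of this measure in $A$.

For each completion $S$ counted on the right of (9), the polynomial $P$ induces a surjection $A\to\mathbb Z$. Let $\mathcal H$ be the set of kernels obtained in this way. Each $H\in\mathcal H$ has
$$\mu(H)=(|E|+R)/N\in[\rho,3\rho].$$
For distinct $H,H'\in\mathcal H$, property (S1) gives
$$\mu(H\cap H')\le(2\beta t+R)/N\le3\beta\rho=\rho/(64K).$$
Since $\mu(Z_i)=(|Y_i|+R)/N$, assumptions 2 and 3 of Lemma 8 are exactly (6) and (S2).

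In the event on the right of (9), the last $R$ points avoid $S_0$ and all lie in one member of $\mathcal H$. This has conditional probability at most $|\mathcal H|(3\rho)^R$. By Lemma 8,
$$\Pr(S\in\mathcal E)\le2^{D+1}\,3^R\,2^{9R+11}K^{2-k}\le2^{12}K^2\,2^{117k}K^{-k}.$$
As $K=2^{120}$, this proves (5), and with it part (a).

### Part (b)

Let $I_l$ be the event that $x_1,\dots,x_l$ are linearly independent, and let $\rho_l$ be the fraction of $X$ in their span. Then $a_l=\mathbb E[\rho_l\mathbf 1_{I_l}]$ is the probability that the first dependence occurs at step $l+1$. Part (a) with $t=\sqrt N$ gives $a_{m-1}\le CN^{-c_1}$ for some absolute $c_1\in(0,\frac12]$.

Let $m-n\le l\le m-2$. Some polynomial with coprime integer coefficients vanishes on the span of the first $l$ points. If those points form a $2$-good tuple, then (G2) gives $\rho_l\le3/4$. Hence
$$a_{l+1}\ge\mathbb E[\rho_l(1-\rho_l)\mathbf 1_{I_l}]\ge\tfrac14(a_l-N^{-1/2}).$$
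With $h=\lfloor c_1n/4\rfloor$, iterating gives
$$\sum_{l=m-h}^{m-1}a_l\le C4^hN^{-c_1}\le CN^{-c_1/2}.$$

Finally, rational dependence implies dependence modulo $2$. So Proposition 7 shows that $I_{m-h}$ fails with probability at most $3\cdot2^{-h}+N^{-1/2}$. Adding these bounds proves (b). ∎

## 6. Proof of Theorem 1

A *circuit* is a minimal linearly dependent subset of $X$. Given a linear order on $X$, a *broken circuit* is a circuit with its least element removed. Let $b_i$ count the $i$-element sets that contain no broken circuit. The theorems of Whitney and Zaslavsky (see [St]) give, for every order,
$$T(n,d)=\sum_ib_i,\qquad\sum_i(-1)^ib_i=0.\tag{10}$$
In particular, $T(n,d)\ge2b_{m-1}$. We average over the order, a device also used by Irmatov [I].

By Theorem 2 and Proposition 7, a fraction $1-O(m^{-c})$ of all $(m-1)$-tuples $S$ are linearly independent and $2$-good, with $\operatorname{ex}(S)\le\sqrt m$. Fix such an $S$.

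Each further point $x$ in its span determines a unique circuit in $S\cup\{x\}$. The relation on this circuit can be written with coprime integer coefficients, so it remains nonzero modulo $2$. By (G1), the circuit has at least $m/4$ elements.

The set $S$ contains a broken circuit only if some such $x$ is the least element of its circuit. In a uniformly random order, this has probability at most $4/\sqrt m$. Hence, for some order,
$$T(n,d)\ge2b_{m-1}\ge(1-O(m^{-c}))\frac{2N^{m-1}}{(m-1)!}.$$
On the other hand,
$$T(n,d)\le Q(n,d)\le2\sum_{i<m}\frac{N^i}{i!}\le\Bigl(1+\frac{2m}N\Bigr)\frac{2N^{m-1}}{(m-1)!}.$$
This proves Theorem 1 and the formula in the abstract. ∎

## 7. Proof of Theorem 3

Now let $\gamma=d/n=\frac12-\varepsilon$ be arbitrary in $(0,\frac12)$. After an invertible real change of basis, we may replace $v(x)$ by the unit vector
$$u(x)=m^{-1/2}\bigl((-1)^{\sum_{i\in I}x_i}\bigr)_{|I|\le d}.$$
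For uniform $x$ we have $\mathbb E\,u(x)u(x)^{\mathsf T}=\mathrm{Id}/m$.

**A fourth-moment bound** (compare [KiS]). For a unit vector $w\in\mathbb R^m$, extended by zero to sets of size greater than $d$, Parseval's identity gives
$$m^2\,\mathbb E(w\cdot u(x))^4=\sum_{B\subseteq[n]}\Bigl(\sum_Iw_Iw_{I\triangle B}\Bigr)^2.$$
For $|B|=b$, let $n_b$ count the sets $I$ with $|I|\le d$ and $|I\triangle B|\le d$. By Cauchy–Schwarz, the terms with $|B|=b$ contribute at most $\min(\binom nb,n_b)$ in total.

For $b\le d/2$ we have $\binom nb\le Ce^{-cd}m$, because $\binom n{i+1}/\binom ni\ge5/3$ whenever $i+1\le3d/4$. For $b>d/2$, put $\lambda=\sqrt{\gamma/(1-\gamma)}<1$. Then
$$n_b\le\lambda^{-2d}\sum_I\lambda^{|I|+|I\triangle B|}=\gamma^{-d}(1-\gamma)^{d-n}(1-4\varepsilon^2)^{b/2}\le(n+1)\,m\,e^{-\varepsilon^2d}.$$
Consequently, for all $w$,
$$\mathbb E(w\cdot u(x))^4\le\eta\,|w|^4/m,\qquad\text{where }\eta=Cn^2e^{-c\varepsilon^2d}.\tag{11}$$

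**The expected corank.** We use the standard leave-one-out resolvent method; see [BZ]. Take independent uniform points $x_1,\dots,x_m$ and put $u_i=u(x_i)$. For $z>0$, let
$$G=\Bigl(z\,\mathrm{Id}+\sum_iu_iu_i^{\mathsf T}\Bigr)^{-1}.$$
Subscripts on $G$ indicate omitted summands. Put $\nu=z\,\mathbb E\operatorname{tr}G/m$ and $F=u_m^{\mathsf T}G_mu_m$. The expected corank of $u_1,\dots,u_m$ is at most $\nu m$.

The identity $m-z\operatorname{tr}G=\sum_iu_i^{\mathsf T}Gu_i$ and the Sherman–Morrison formula give
$$\nu=\mathbb E\frac1{1+F},\qquad\mathbb EF=\frac{\mathbb E\operatorname{tr}G_m}m\ge\frac\nu z .$$

Translations of the cube modulo $2$ act transitively on the vectors $u(x)$ by orthogonal maps. So $\mathbb E[F\mid x_m]$ is constant. Omitting the $i$-th summand changes $F$ by at most $(u_m^{\mathsf T}G_{i,m}u_i)^2$, and $\|G_{i,m}\|\le1/z$. The Efron–Stein inequality, applied conditionally on $x_m$, and (11) now give $\operatorname{Var}F\le\eta z^{-4}$.

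Since $1/(1+F)$ is $1$-Lipschitz for $F\ge0$, we obtain $\nu\le z/\nu+\eta^{1/2}z^{-2}$. Taking $z=\eta^{1/5}$ gives $\nu\le2\eta^{1/10}$. Hence at least half of all $m$-tuples contain a linearly independent set of size at least $m-4\eta^{1/10}m$.

**Counting.** We use Anthony's deletion argument [A2]. By Lemma 4(a), every further point in the span of such an independent set is represented using at least $2^d$ of its elements. A random choice of $\lceil nm2^{-d}\rceil$ elements, with repetition, misses a given representation with probability at most $e^{-n}<1/N$. Some choice therefore meets every representation. Deleting it leaves an independent set $S$ with $\operatorname{ex}(S)=0$, and these two properties pass to subsets.

Put $h=\lceil4\eta^{1/10}m\rceil+\lceil nm2^{-d}\rceil$. If $h\le m$, then at least half of all $m$-tuples contain such a set of size $m-h$. Each such set occurs in at most $m!\,N^h$ tuples, and it contains no broken circuit. By (10),
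$$T\ge\frac{N^{m-h}}{2\,m!}.$$
This also holds trivially if $h>m$. Since $m\le N/2$, we have $Q\le2mN^m/m!$. Using $m\ge2^d$ to absorb the rounding, we conclude that
$$\log_2(Q/T)\le nh+n+1\le Cn^2e^{-c\varepsilon^2d}m .$$

**The uniform estimate.** For $d\le cn$, use Theorem 1 and [X]. For $cn<d\le n/2-C'\sqrt{n\log n}$ with $C'$ large, the bound just proved is at most $m/n$, while $\log_2Q\ge m$.

For the remaining $d<n/2$, we use [A2, Theorem D(i)]. It states that, for large $n$ and an absolute $\delta_0>0$, if $a=\ln(N/m)\le\delta_0n$ then
$$1-\frac{\log T}{\log Q}\le C\,\frac{a+\ln(n/a)}n .$$
In this range $\ln2\le a=O(\log n)$, so the right side is $O((\log n)/n)$. Finally, for $d\ge\lceil n/2\rceil$, use $T\sim Q\sim2^N$ from [A3]. ∎
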